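\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{xspace,thmtools,thm-restate}
\usepackage[colorlinks=true]{hyperref}
\usepackage[nameinlink,capitalize]{cleveref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]

\newcommand{\congest}{\ensuremath{\mathsf{CONGEST}}\xspace}
\newcommand{\local}{\ensuremath{\mathsf{LOCAL}}\xspace}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\opt}{\operatorname{opt}}
\newcommand{\sdp}{\operatorname{sdp}}
\newcommand{\lp}{\operatorname{lp}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\score}{\operatorname{score}}
\newcommand{\alp}{\alpha^{\mathrm{LP}}_\Lambda}
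\newcommand{\asdp}{\alpha^{\mathrm{SDP}}_\Lambda}
\newcommand{\agw}{\alpha_{\mathrm{GW}}}
\renewcommand{\paragraph}[1]{\par\vspace{0.15cm}\noindent{\bf #1}:}

\title{Closing the \local--\congest Gap for Constraint Satisfaction\\ in General Networks via Power Iteration with Deletions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the \local model, every maximum constraint satisfaction problem (CSP) has a $(1-\eps)$-approximation in $O(\eps^{-1}\log n)$ rounds. Much less is known in the \congest model. Approximation schemes exist for networks excluding a minor [Chang and Su, PODC 2022]. On general networks, the best published ratio in polylogarithmic time for maximum cut or correlation clustering is, to our knowledge, the $1/2$ of a random assignment.

We show that the basic semidefinite relaxation of every CSP can be solved and optimally rounded in $\eps^{-O(1)}\log n$ rounds of \congest, on every weighted network. In particular, $O(\log n)$ rounds suffice for a $0.878$-approximate maximum cut and a $0.766$-approximate correlation clustering.

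Both the time and the ratio are the best possible. Every ratio strictly between the integrality ratios of the basic linear and semidefinite relaxations has complexity $\Theta(\log n)$ in \emph{both} models. Assuming the Unique Games Conjecture, no larger ratio is achievable in $n^{o(1)}$ rounds of \congest unless 3SAT has subexponential circuits. Thus, above the linear programming ratio, the two models separate exactly where approximation becomes NP-hard.

Our main tool is a power iteration that deletes a coordinate once it has accumulated enough mass. It finds a well-spread direction of positive curvature in $O(\log n)$ steps, and we implement each step with $O(\log n)$ bits per edge.
\end{abstract}

\tableofcontents

\section{Introduction}

In the \local and \congest models, the vertices of an $n$-vertex network compute in synchronous rounds and exchange messages with their neighbors. Local computation is free, and the cost of an algorithm is its number of rounds. A message may have any length in \local and has $O(\log n)$ bits in \congest.

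For approximation problems, this difference matters a great deal. A \local algorithm can cut the network into low-diameter clusters, collect each cluster at one vertex, and solve it by brute force~\cite{GKM17,CLS17}. Chang and Su~\cite{CS22} showed that the same plan works in \congest when the network excludes a fixed minor, because each cluster of an expander decomposition then has a vertex of very high degree. A general network has no such vertices. This leaves a basic question: which approximation ratios can \congest achieve on general networks as quickly as \local?

\paragraph{Our Contribution}
We answer this question for all constraint satisfaction problems, in the range of ratios above the basic linear program. For the ratios achievable by the basic semidefinite program, limiting the bandwidth costs only a constant factor. Beyond those ratios, under standard complexity assumptions, it raises the round complexity from logarithmic to polynomial.

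\paragraph{Notation}
We write $[q]=\{1,\ldots,q\}$. All vertices know $n$, which our algorithms use only as an upper bound. An event holds with high probability (w.h.p.) if it fails with probability at most $n^{-C}$, for a constant $C$ of our choice. The approximation ratio of a randomized algorithm refers to its expected value. Our algorithms use only private randomness.

\subsection{Our Results}

\paragraph{Constraint Satisfaction}
A CSP is specified by a finite set $\Lambda$ of nonzero rational payoff functions $P\colon[q]^{k'}\to[0,1]$, where $q\geq 2$ and $k'\le k$. An \emph{instance} $I$ consists of variables and constraints. A constraint $e$ applies some $P_e\in\Lambda$ to a tuple of distinct variables and has a weight $w_e$, with $\sum_e w_e=1$. The \emph{value} of an assignment is its weighted average payoff, and $\opt(I)$ is the maximum value.

In the distributed problem, the vertices are the variables, and two vertices are adjacent if they share a constraint. Each vertex knows the constraints containing it and must output its own label. Weights are given, before normalization, as positive integers bounded by $\poly(n)$. For $k=2$, this is the usual setting of a problem on the edges of the network.

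Let $\lp(I)\ge\sdp(I)\ge\opt(I)$ be the values of the basic linear and semidefinite relaxations, defined in \cref{sec:prelim}. Taking infima over all instances $J$, set
\[
\alp=\inf_J\frac{\opt(J)}{\lp(J)},\qquad
\asdp=\inf_J\frac{\opt(J)}{\sdp(J)},\qquad
S_\Lambda(c)=\inf_{J:\ \sdp(J)\ge c}\opt(J).
\]
The curve $S_\Lambda$ is the best guarantee that any rounding of the semidefinite relaxation can have.

\begin{restatable}{theorem}{thmmain}\label{thm:main}
For every CSP $\Lambda$ and every $0<\eps<1$, there is a \congest algorithm that runs in $\eps^{-O(1)}\log n$ rounds and, on every instance $I$, outputs with probability at least $1-\eps$ an assignment of value at least $S_\Lambda(\sdp(I)-\eps)-\eps$. In particular, an $(\asdp-\eps)$-approximation can be computed in $\eps^{-O(1)}\log n$ rounds.
\end{restatable}

The leading constant depends on $\Lambda$, but the exponent of $\eps$ does not. There is no assumption on the degrees or the diameter.

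\paragraph{The \local--\congest Gap}
Combining \cref{thm:main} with two lower bounds gives the following classification.

\begin{restatable}{theorem}{thmgap}\label{thm:gap}
Fix a CSP $\Lambda$ and a ratio $\alpha$.
\begin{enumerate}
\item If $\alp<\alpha<\asdp$, then the randomized complexity of $\alpha$-approximation is $\Theta(\log n)$ in both \local and \congest.
\item If $\asdp<\alpha<1$, then the complexity in \local is $\Theta(\log n)$. Assuming the Unique Games Conjecture, there is no $n^{o(1)}$-round \congest algorithm unless 3SAT on $N$ variables has circuits of size $2^{N^{o(1)}}$.
\end{enumerate}
\end{restatable}

The \congest lower bound holds on bounded-degree networks and allows unlimited local computation. A proof of the Unique Games Conjecture~\cite{Kho02} was recently announced~\cite{OAI26}. We keep it as a hypothesis, and it is used nowhere else.

\begin{table}[htbp]\centering\small
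\caption{Approximating maximum cut and agreement maximization correlation clustering, for constant $\eps>0$.}\label{tab:results}
\begin{tabular}{|l|l|l|l|l|}\hline
Citation & Problem & Ratio & Rounds & Model\\\hline
Folklore & Both & $1/2$ & $0$ & \congest\\
\cite{KS18} & Both (deterministic) & $1/2-\eps$ & $O(\log^* n)$ & \congest\\
\cite{CLS17} & Cut (bipartite) & $1-\eps$ & $O(\log n)$ & \congest\\
\cite{BCD19} & Cut (unweighted) & $1-\eps$ & $n\cdot\poly(\log n)$ & \congest\\
\cite{CS22} & Clustering ($H$-minor-free) & $1-\eps$ & $\poly(\log n)$ & \congest\\
\cite{CLS17} & Cut & $1-\eps$ & $O(\log n)$ & \local\\\hline
\cref{thm:cut} & Cut & $0.878$ & $\Theta(\log n)$ & \congest\\
\cref{thm:cc} & Clustering & $0.766$ & $\Theta(\log n)$ & \congest\\\hline
\end{tabular}
\end{table}

\paragraph{Maximum Cut}
Censor-Hillel, Levy, and Shachnai~\cite{CLS17} asked how many rounds are needed to beat the ratio $1/2$ for maximum cut. They settled for \local or for bipartite networks, noting that the semidefinite programming approach relies on global computation. \Cref{tab:results} lists the earlier bounds. Let $\agw=0.878\ldots$ be the Goemans--Williamson constant~\cite{GW95}.

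\begin{restatable}{theorem}{thmcut}\label{thm:cut}
For every constant $1/2<\alpha<\agw$, computing an $\alpha$-approximate maximum weight cut takes $\Theta(\log n)$ rounds in \congest. Under the assumptions of \cref{thm:gap}, no constant ratio $\alpha>\agw$ is achievable in $n^{o(1)}$ rounds.
\end{restatable}

\paragraph{Correlation Clustering}
Here each edge is positive or negative. The goal is to partition the vertices so as to maximize the weight of positive edges inside clusters plus the weight of negative edges between clusters. Chang and Su~\cite{CS22} treated $H$-minor-free networks. On general networks, we come arbitrarily close to the sequential ratio of Swamy~\cite{Swa04}.

\begin{restatable}{theorem}{thmcc}\label{thm:cc}
For every constant $1/2<\alpha<0.7666$, computing an $\alpha$-approximate agreement maximization correlation clustering takes $\Theta(\log n)$ rounds in \congest.
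\end{restatable}

\paragraph{Remark}
We do not classify the ratios below $\alp$ for a general CSP, or the two thresholds themselves. For maximum cut and correlation clustering, the ratio $1/2$ needs no communication. Our algorithms are randomized, and we do not know how to derandomize them in polylogarithmically many rounds.

\subsection{Our Framework}

Fast semidefinite programming solvers~\cite{AK07,Ste10} perform logarithmically many multiplicative weight updates, each of which applies a matrix exponential. The two nested loops already cost more than $O(\log n)$ rounds. We need a solver in which the number of rounds is that of a \emph{constant} number of power iterations.

Constantly many improvement steps suffice if each step finds a vector $y$ that has $y^{\mathsf T}Ay$ large, for a given matrix $A$, and is spread over a constant fraction of the network. The ordinary power method fails at this task, since the top eigenvector may live on a handful of vertices. We use three ideas.

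\paragraph{Deletions}
We run the power method from a tiny random vector and permanently delete a coordinate once its accumulated squared value exceeds $1$. The accumulated iterates are then spread out, and an energy identity shows that they have a good Rayleigh quotient. The product of the changing matrices does not commute, but the deletions are nested. Read backward in time, the process only gains coordinates, so its Rayleigh quotient never decreases. Hence it grows exponentially until no good direction survives. This takes $O(\log n)$ steps and forces many deletions.

\paragraph{Fresh Runs}
If the deletions depended on the vector being iterated, they could cancel its growth. We therefore carry $\Theta(\log n)$ independent runs and spend a few fresh ones on each step's decisions. The bandwidth then allows only $O(1)$ bits per run. We send each real number through a randomized rounding whose error is \emph{exactly} independent of the number, so the process stays linear.

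\paragraph{A Diagonal Schedule}
The precision used in a step is estimated from a constant number of samples, so it is sometimes far too fine. If all runs executed that step together, the message would be too long. Instead we stagger the runs so that each message contains at most a constant number of updates from any one step. The costs of the bad estimates then average out within every message.

\subsection{Applying Our Framework}

We replace the semidefinite program by a smooth concave objective. A solution that is far from optimal has either a large gradient or a spread-out direction of positive curvature. Each iteration moves along the gradient and appends the output of our framework as a new coordinate. After $\eps^{-O(1)}$ iterations we have a nearly optimal solution of dimension $\eps^{-O(1)}$.

In such a low dimension, there is a short universal list of rounding functions, one of which is nearly optimal. Each cluster of a low-diameter decomposition evaluates the list and picks the best entry. No vertex ever learns the topology of its cluster.

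\subsection{Related Work}

\paragraph{Distributed Approximation}
The results of~\cite{CS22} were later extended to weighted matching in general networks~\cite{HS23} and accelerated on minor-free networks~\cite{Cha23}. Expander decompositions~\cite{CS20} and the simulation of parallel algorithms on expanders~\cite{GL18} offer another route to general networks, but the known simulation loses a factor $2^{O(\sqrt{\log n})}$. Unconditional \congest lower bounds are known for exact weighted maximum cut and for approximate independent set~\cite{BCD19,EGK20}.

\paragraph{Approximability of CSPs}
Raghavendra~\cite{Rag08} proved that the basic semidefinite relaxation is optimal under the Unique Games Conjecture, and Raghavendra and Steurer~\cite{RS09} gave a matching rounding scheme. Our rounding adapts their variable folding and robustness arguments. Our lower bounds combine standard ingredients: Raghavendra's theorem, Trevisan's degree reduction~\cite{Tre01}, and the planting of linear programming solutions, which Yoshida~\cite{Yos11} used in the query model. The new part of this paper is the $O(\log n)$-round solver.

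\paragraph{Related Techniques}
Our outer loop follows low-rank methods that add one direction at a time~\cite{Haz08} or alternate gradient and curvature steps~\cite{MMMO17}. Trevisan~\cite{Tre12} approximates maximum cut by repeatedly removing the large coordinates of an eigenvector, and Adil and Saranurak~\cite{AS24} maintain the top eigenvector of a decreasing matrix. Both recompute eigenvectors, whereas we run a single iteration through all the deletions. Our rounding of messages rests on the band-limiting principle of Widrow's quantization theorem~\cite{Wid56}, and our schedule is a wavefront schedule in the sense of Lamport~\cite{Lam74}.

\subsection{Organization}

\Cref{sec:power} develops the power iteration with deletions. \Cref{sec:sdp} uses it to solve the semidefinite relaxation. \Cref{sec:apps} rounds the solution, proving \cref{thm:main} and the upper bounds in \cref{thm:cut,thm:cc}. \Cref{sec:lower} proves the lower bounds.

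\section{Power Iteration with Deletions}\label{sec:power}

Let $\II$ be a set of indices, with $O(1)$ indices stored at each vertex. Each index has a weight $\pi_i\ge1/\poly(n)$, and $\sum_i\pi_i\le1$. We write
\[
\langle f,g\rangle_\pi=\sum_i\pi_i\langle f_i,g_i\rangle,\qquad \|f\|_\pi^2=\langle f,f\rangle_\pi,
\]
where the entries $f_i,g_i$ may be scalars or vectors.

\paragraph{Local Matrices}
A matrix $A\in\R^{\II\times\II}$ is \emph{local} if it meets the following conditions.
\begin{itemize}
\item $\pi_iA_{ij}=\pi_jA_{ji}$ for all $i,j$, and $\sum_j|A_{ij}|\le1$ for all $i$.
\item $A_{ij}=0$ unless $i$ and $j$ are stored at equal or adjacent vertices.
\item The vertex storing $i$ knows row $i$.
\end{itemize}
Such a matrix is self-adjoint for $\langle\cdot,\cdot\rangle_\pi$ and has operator norm at most $1$. Define
\[
\val(A)=\max\{\langle x,Ax\rangle_\pi : \text{each $x_i$ is a vector of length at most $1$}\}\in[0,1].
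\]
Fix $0<\gamma\le1/2$. By increasing $n$ if necessary, we assume $n\ge1/\gamma$. Our goal is a random $y\in\R^\II$ with bounded fourth moments and $\E\langle y,Ay\rangle_\pi\ge\Omega(\gamma)(\val(A)-O(\gamma))$.

\subsection{Sending a Real Number}

Let $\varphi$ be the probability density proportional to $(\sin(t/2)/t)^6$. It is symmetric, it decays as $O(t^{-6})$, and its Fourier transform is supported in $[-3,3]$. Let $\DD$ be the distribution with density $\varphi*\varphi$, and let $\nu$ be its variance. The fourth moment of $\DD$ is finite.

\begin{lemma}\label{lem:channel}
Suppose a sender holds $z\in\R$, and both parties know $s>0$. The sender can transmit one integer $\ell$ with $\E|\ell|\le|z|/s+O(1)$ so that the receiver obtains $z+s\xi$, where $\xi$ has distribution $\DD$ for every $z$ and $s$.
\end{lemma}
\begin{proof}
Let $a=z/s$. The sender picks $\ell\in\mathbb Z$ with probability $\varphi(\ell-a)$. The receiver draws $\xi'$ with density $\varphi$ and outputs $s(\ell+\xi')$.

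For each $b$, the functions $t\mapsto\varphi(t-a)$ and $t\mapsto\varphi(t-a)\varphi(b-t)$ have Fourier transforms supported in $[-6,6]\subset(-2\pi,2\pi)$. By Poisson summation, their sums over the integers equal their integrals:
\[
\sum_\ell\varphi(\ell-a)=1,\qquad \sum_\ell\varphi(\ell-a)\varphi(b-\ell)=(\varphi*\varphi)(b-a).
\]
The first identity shows that the sender's rule is a distribution. The second shows that $\ell+\xi'-a$ has distribution $\DD$. The decay of $\varphi$ gives $\E|\ell-a|=O(1)$.
\end{proof}

\begin{lemma}\label{lem:linear}
Let $Z$ be a finite linear combination of independent samples of $\DD$, with variance $\sigma^2>0$. Then $\E Z^4=O(\sigma^4)$, and $\Pr[|Z|\le x\sigma]=O(x)$ for all $x>0$. The constants are absolute.
\end{lemma}
\begin{proof}
The first bound follows by expanding the fourth power. For the second, the characteristic function of $\DD$ is $1-\nu\omega^2/2+o(\omega^2)$ near $0$, is continuous, has modulus less than $1$ for $\omega\ne0$, and vanishes outside $[-3,3]$. Its modulus is therefore at most $e^{-c\omega^2}$ everywhere, for some $c>0$. The characteristic function of $Z$ thus has modulus at most $e^{-c\sigma^2\omega^2/\nu}$. By Fourier inversion, the density of $Z$ is $O(1/\sigma)$.
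\end{proof}

\subsection{The Process}

Let $T=\Theta(\gamma^{-2}\log n)$, with a sufficiently large constant, and let
\[
B=\frac{I+\gamma A}{1+2\gamma^2}.
\]
This matrix is positive semidefinite. Its absolute row sums are at most $2$, and $B_{ii}\ge1/3$.

For each $\tau\in\{0,\ldots,T\}$ there are four \emph{test runs} and one \emph{output run} with \emph{deadline} $\tau$. A run $\rho$ with deadline $\tau$ is a sequence of vectors $z^\rho(0),\ldots,z^\rho(\tau)\in\R^\II$. It has its own \emph{noise variables} $\xi^\rho_i$ and $\xi^\rho_{ij}(t)$, and all noise variables are independent samples of $\DD$. The process is given in \cref{fig:process}.

\begin{figure}[ht]\centering
\fbox{\begin{minipage}{0.95\textwidth}\small
Initialize $z^\rho_i(0)=\sqrt{\gamma^3/(32\nu)}\;\xi^\rho_i$ for every run $\rho$ and index $i$. For $t=0,\ldots,T$:
\begin{enumerate}
\item {\bf Test.} Let $m_i(t)$ be the maximum of $|z_i^\rho(t)|$ over the four test runs with deadline $t$.
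\item {\bf Delete.} Let $U_t=\{i: m_i(0)^2+\cdots+m_i(t)^2\le1\}$. Let $\Pi_t$ be the projection that zeroes the coordinates outside $U_t$.
\item {\bf Choose precision.} For $j\in U_t$, let $s_j(t)$ be the largest integer power of $2$ that is at most $\gamma\, m_j(t)/(4\sqrt\nu)$.
\item {\bf Update.} For every run $\rho$ with deadline greater than $t$ and every $i$, set
\[
z_i^\rho(t+1)=\sum_{j\in U_t}B_{ij}\bigl(z_j^\rho(t)+s_j(t)\,\xi^\rho_{ij}(t)\bigr).
\]
\end{enumerate}
Return $y=\sum_{t=0}^T\Pi_t\,z^{\rho_t}(t)$, where $\rho_t$ is the output run with deadline $t$.
\end{minipage}}
\caption{Power iteration with deletions.}\label{fig:process}
\end{figure}

\paragraph{The History}
Let $\HH_t$ be the $\sigma$-algebra generated by the noise variables of the test runs with deadline at most $t$. Let $\HH_{-1}$ be trivial and $U_{-1}=\II$. By induction, $m(t)$, $U_t$, and $s(t)$ are determined by $\HH_t$. Each $z^\rho_i(t)$ is a linear combination of the noise variables of $\rho$, with coefficients that are determined by $\HH_{t-1}$ and are the same for all runs.

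For the analysis we add a \emph{reference run} $z(0),\ldots,z(T)$, which follows the same update rule and influences nothing. Put $\sigma_i(t)^2=\E[z_i(t)^2\mid\HH_{t-1}]$. If $t\ge1$ and $i\in U_{t-1}$, the noise term with $j=i$ gives
\begin{equation}\label{eq:floor}
\sigma_i(t)\ge\sqrt\nu\,s_i(t-1)/3.
\end{equation}
By induction, $\sigma_i(t)$ and $m_i(t)$ are almost surely positive for $i\in U_{t-1}$, so the process is well defined.

Given $\HH_{t-1}$, the four test vectors with deadline $t$ are independent copies of $z(t)$. By \cref{lem:linear}, for $i\in U_{t-1}$ we have
\begin{equation}\label{eq:test}
\E[m_i(t)^2\mid\HH_{t-1}]\le4\sigma_i(t)^2,\qquad
\Pr[m_i(t)\le x\sigma_i(t)\mid\HH_{t-1}]=O(x^4).
\end{equation}
The first inequality holds for every $i$. Given $\HH_T$, the output runs are independent, have mean zero, and are distributed as the reference run. Therefore
\begin{equation}\label{eq:output}
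\E\langle y,Ay\rangle_\pi=\sum_{t=0}^T\E\langle\Pi_tz(t),A\Pi_tz(t)\rangle_\pi,\qquad
\E\|y\|_\pi^2=\sum_{t=0}^T\E\|\Pi_tz(t)\|_\pi^2.
\end{equation}

\subsection{The Analysis}

We first show that the output is spread out.

\begin{lemma}\label{lem:fourth}
For every index $i$, we have $\E y_i^4=O(1)$.
\end{lemma}
\begin{proof}
Write $\sigma_t=\sigma_i(t)$, and define
\[
a_t=\sigma_t^2\,\one[i\in U_t],\qquad b_t=\min\{m_i(t)^2,1\}\,\one[i\in U_{t-1}].
\]
Given $\HH_T$, the entry $y_i$ is a linear combination of independent samples of $\DD$ with variance $\sum_ta_t$. By \cref{lem:linear}, it suffices to bound $\E(\sum_ta_t)^2$. The deletion rule ensures that $\sum_tb_t\le2$.

Condition on $\HH_{t-1}$ and suppose $i\in U_{t-1}$. Survival requires $m_i(t)\le1$, which by \eqref{eq:test} has probability $O(\min\{1,\sigma_t^{-4}\})$. So the conditional expectation of $a_t+a_t^2$ is $O(\min\{\sigma_t^2,1\})$. Also by \eqref{eq:test}, we have $m_i(t)=\Omega(\sigma_t)$ with probability at least $1/2$. So the conditional expectation of $b_t$ is $\Omega(\min\{\sigma_t^2,1\})$. If $i\notin U_{t-1}$, then $a_t=b_t=0$. Thus, for an absolute constant $C$,
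\[
\E[a_t+a_t^2\mid\HH_{t-1}]\le C\,\E[b_t\mid\HH_{t-1}].
\]
It follows that $\E\sum_t(a_t+a_t^2)\le2C$ and $\E[\sum_{t'>t}a_{t'}\mid\HH_t]\le2C$. Hence
\[
\E\Bigl(\sum_ta_t\Bigr)^2=\sum_t\E a_t^2+2\sum_t\E\Bigl[a_t\sum_{t'>t}a_{t'}\Bigr]\le2C+8C^2.\qedhere
\]
\end{proof}

Let $W=\sum_{t=0}^T\E\|z(t)\|_\pi^2$ be the total energy. The process starts with almost no energy and the matrix $B$ is slightly damped, so energy can only come from positive directions of $A$.

\begin{lemma}\label{lem:energy}
We have $\E\langle y,Ay\rangle_\pi\ge\gamma W/2-\gamma^2/16$.
\end{lemma}
\begin{proof}
For each $j$, we have $\sum_i\pi_iB_{ij}^2\le2\sum_i\pi_j|B_{ji}|\le4\pi_j$. By \eqref{eq:test} and the choice of $s_j(t)$, the noise in one update contributes energy
\[
\nu\,\E\sum_{j\in U_t}\sum_i\pi_iB_{ij}^2s_j(t)^2\le\frac{\gamma^2}{4}\sum_j\pi_j\,\E m_j(t)^2\le\gamma^2\,\E\|z(t)\|_\pi^2.
\]
Thus $\E\|z(t+1)\|_\pi^2\le\E\|B\Pi_tz(t)\|_\pi^2+\gamma^2\E\|z(t)\|_\pi^2$. In particular, $W$ is finite. For every vector $f$,
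\[
(1+2\gamma^2)^2\|Bf\|_\pi^2\le(1+\gamma^2)\|f\|_\pi^2+2\gamma\langle f,Af\rangle_\pi.
\]
Sum the energy inequalities over $t<T$, and add the nonnegative terms for $t=T$ to the right side. Using $\E\|z(0)\|_\pi^2\le\gamma^3/32$ and \eqref{eq:output}, we get
\[
(1+2\gamma^2)^2\bigl((1-\gamma^2)W-\gamma^3/32\bigr)\le(1+\gamma^2)W+2\gamma\,\E\langle y,Ay\rangle_\pi.
\]
For $\gamma\le1/2$, we have $(1+2\gamma^2)^2(1-\gamma^2)\ge1+2\gamma^2$ and $(1+2\gamma^2)^2\le4$. The lemma follows.
\end{proof}

The next lemma is the reason that a single power iteration suffices.

\begin{lemma}\label{lem:growth}
Let $U_0\supseteq\cdots\supseteq U_T$ be any nested sets, and let $J=\Pi_TB\Pi_{T-1}B\cdots B\Pi_0$. Suppose that some nonzero $f$ supported on $U_T$ has $\langle f,Bf\rangle_\pi\ge\lambda\|f\|_\pi^2$, where $\lambda>0$. Then $J$ has operator norm at least $\lambda^T$.
\end{lemma}
\begin{proof}
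Set $f_T=f$ and $f_{t-1}=\Pi_{t-1}Bf_t$, so that $f_0=J^*f$. We claim that each $f_t$ has Rayleigh quotient at least $\lambda$ with respect to $B$, and that $\|f_{t-1}\|_\pi\ge\lambda\|f_t\|_\pi$.

Suppose $f_t$ has Rayleigh quotient at least $\lambda$. Let $D=\Pi_{t-1}B\Pi_{t-1}$, which is positive semidefinite. Since $U_t\subseteq U_{t-1}$, we have $f_{t-1}=Df_t$ and $\langle f_t,Df_t\rangle_\pi=\langle f_t,Bf_t\rangle_\pi$. Cauchy--Schwarz gives $\|f_{t-1}\|_\pi\ge\lambda\|f_t\|_\pi$. Moreover,
\[
\frac{\langle f_{t-1},Bf_{t-1}\rangle_\pi}{\|f_{t-1}\|_\pi^2}
=\frac{\langle f_t,D^3f_t\rangle_\pi}{\langle f_t,D^2f_t\rangle_\pi}
\ge\frac{\langle f_t,Df_t\rangle_\pi}{\|f_t\|_\pi^2}\ge\lambda.
\]
The first inequality is $\E X^3\ge\E X^2\cdot\E X$ for a nonnegative random variable $X$, applied to the spectral measure of $f_t$. Hence $\|J^*f\|_\pi\ge\lambda^T\|f\|_\pi$.
\end{proof}

\begin{lemma}\label{lem:mass}
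We have $W\ge(\val(A)-5\gamma)/8$.
\end{lemma}
\begin{proof}
Call the history \emph{bad} if some $f$ supported on $U_T$ has $\langle f,Af\rangle_\pi>4\gamma\|f\|_\pi^2$. In that case \cref{lem:growth} applies with $\lambda=1+\gamma^2\le(1+4\gamma^2)/(1+2\gamma^2)$. Given $\HH_T$, the vector $\Pi_Tz(T)$ is $Jz(0)$ plus independent noise of mean zero. Let $e_i$ be the coordinate vectors. The vectors $e_i/\sqrt{\pi_i}$ form an orthonormal basis, so on a bad history
\[
\E\bigl[\|\Pi_Tz(T)\|_\pi^2\bigm|\HH_T\bigr]\ge\frac{\gamma^3}{32}\sum_i\|Je_i\|_\pi^2\ge\frac{\gamma^3}{32}\,(1+\gamma^2)^{2T}\min_i\pi_i.
\]
By \eqref{eq:output} and \cref{lem:fourth}, the expectation of the left side is $O(1)$. By our choice of $T$, the history is therefore bad with probability at most $\gamma$.

Let $p=\sum_{i\notin U_T}\pi_i$ be the deleted weight. Suppose the history is not bad, and consider $\langle x,Ax\rangle_\pi$ for vectors $x_i$ of length at most $1$. The pairs inside $U_T$ contribute at most $4\gamma$, and the remaining pairs contribute at most $2p$. So we always have $\val(A)\le4\gamma+2p+\one[\text{bad}]$, and hence $\E p\ge(\val(A)-5\gamma)/2$.

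Finally, a deleted index has $\sum_tm_i(t)^2>1$. By \eqref{eq:test}, this gives $\E p\le4W$.
\end{proof}

\subsection{Implementation}

\begin{lemma}\label{lem:implement}
The process can be executed exactly by a \congest algorithm that finishes within $O(\gamma^{-4}\log(1/\gamma)\log n)$ rounds w.h.p.
\end{lemma}
\begin{proof}
We use \emph{phases} $1,\ldots,2T-1$. A run with deadline $\tau$ performs its update from step $t$ to step $t+1$ in phase $\tau+t$, for $0\le t<\tau$. Its previous update took place one phase earlier. The update also needs $U_t$ and $s(t)$. These come from the test runs with deadline $t$, which are complete before phase $2t+1\le\tau+t$. So the schedule respects all dependencies.

In phase $2t+1$, each index $j$ tells its neighbors whether $j\in U_t$ and, if so, the exponent of $s_j(t)$. To perform an update, each $j\in U_t$ sends $z_j^\rho(t)$ to each index $i$ at the same or an adjacent vertex, using \cref{lem:channel} with $s=s_j(t)$ and fresh randomness. Conditioned on all earlier events, the resulting noise has distribution $\DD$. The noise variables are therefore independent, as required.

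\paragraph{Exponents}
By \eqref{eq:floor} and \eqref{eq:test}, w.h.p.\ we have $s_j(0)\ge1/\poly(n)$ and $s_j(t)\ge s_j(t-1)/\poly(n)$ whenever these quantities are defined. Also $s_j(t)=O(1)$. So every exponent has absolute value $O(T\log n)$ and fits in $O(\log n)$ bits.

\paragraph{Integers}
Fix a sender $j$, a receiver $i$, and a phase $p$. Let $\mathcal P$ be the set of pairs $(\rho,t)$ for which $j$ sends an integer $\ell_{\rho,t}$ to $i$ in this phase. Each run occurs in at most one pair, each step occurs in at most five pairs, and $|\mathcal P|\le5T$. With a self-delimiting code, the message has $O(T+\log\prod_{\mathcal P}(1+|\ell_{\rho,t}|))$ bits. Define
\[
X_1=\prod_{\mathcal P}\frac{1+|\ell_{\rho,t}|}{1+|z_j^\rho(t)|/s_j(t)},\qquad
X_2=\prod_{\mathcal P}\Bigl(1+\frac{|z_j^\rho(t)|}{\sigma_j(t)}\Bigr),\qquad
X_3=\prod_{t:\,j\in U_{t-1}}\Bigl(1+\frac{\sigma_j(t)}{m_j(t)}\Bigr).
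\]
Since $s_j(t)=\Omega(\gamma\,m_j(t))$, we have
\[
\prod_{\mathcal P}(1+|\ell_{\rho,t}|)\le(2/\gamma)^{O(T)}X_1X_2X_3^5.
\]
We claim that each of $X_1,X_2,X_3$ has expectation $2^{O(T)}$.
\begin{itemize}
\item Given the state at the start of the phase, the integers are drawn independently. By \cref{lem:channel}, each factor of $X_1$ has conditional expectation $O(1)$.
\item Let $t^*$ be the largest integer less than $p/2$. Every step occurring in $\mathcal P$ is at most $t^*$, and every run occurring in $\mathcal P$ has deadline greater than $t^*$. Given $\HH_{t^*}$, the set $\mathcal P$ is fixed and the factors of $X_2$ are independent, each with expectation at most $2$.
\item The factor of $X_3$ at step $t$ is determined by $\HH_t$. By \eqref{eq:test}, its expectation given $\HH_{t-1}$ is $O(1)$.
\end{itemize}
By Markov's inequality and a union bound over $i,j,p$, w.h.p.\ every message has $O(T\log(1/\gamma)+\log n)$ bits. Each phase then takes $O(\gamma^{-2}\log(1/\gamma))$ rounds.
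\end{proof}

\subsection{Summary}

\Cref{lem:fourth,lem:energy,lem:mass,lem:implement} together give our main tool.

\begin{theorem}\label{thm:oracle}
Given a local matrix $A$ and $0<\gamma\le1/2$, the vertices can compute a random vector $y\in\R^\II$ with the following properties.
\begin{description}
\item[Spread:] $\E y_i^4=O(1)$ for every $i$.
\item[Gain:] $\E\langle y,Ay\rangle_\pi\ge\frac{\gamma}{16}(\val(A)-6\gamma)$.
\item[Time:] The computation takes $O(\gamma^{-4}\log(1/\gamma)\log n)$ rounds of \congest w.h.p.
\end{description}
\end{theorem}

The expectations refer to an execution in which all messages are delivered in full. When using the theorem, we analyze that execution and allot a fixed number of rounds to each phase. The event that some message does not fit is added to the failure probability at the end.

\section{Solving the Semidefinite Relaxation}\label{sec:sdp}

From now on, hidden constants may depend on $\Lambda$. The norm of a matrix is its Frobenius norm. Variables that occur in no constraint are ignored.

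\subsection{Preliminaries}\label{sec:prelim}

A \emph{local distribution} $\mu_e$ is a distribution on the assignments to the variables of $e$. We write $P_e(\mu_e)$ for its expected payoff.

\paragraph{The Basic Linear Program}
The value $\lp(I)$ is the maximum of $\sum_ew_eP_e(\mu_e)$ over local distributions such that each variable has the same marginal in all constraints containing it.

\paragraph{The Basic Semidefinite Program}
Let $\II$ be the set of pairs $(v,a)$ with $v$ a variable and $a\in[q-1]$. Let $\II_e$ be the set of pairs whose variable belongs to $e$. An assignment to $e$ gives a $0/1$ vector $\chi$ indexed by $\{0\}\cup\II_e$, where $\chi_0=1$ and $\chi_{(v,a)}$ indicates whether $v$ has label $a$. Put $M(\mu_e)=\E_{\mu_e}[\chi\chi^{\mathsf T}]$, and note that $\|M(\mu_e)\|\le k+1$.

A \emph{vector solution} $x$ consists of the first basis vector $x_0$ and a vector $x_i$ for each $i\in\II$. Let $X_e(x)$ be the Gram matrix of the vectors indexed by $\{0\}\cup\II_e$. Then
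\[
\sdp(I)=\max\Bigl\{\sum_ew_eP_e(\mu_e) : X_e(x)=M(\mu_e)\text{ for all }e\Bigr\}.
\]
This is the relaxation of~\cite{Rag08,RS09}, with the redundant vectors $x_{(v,q)}=x_0-\sum_{a<q}x_{(v,a)}$ omitted.

\paragraph{A Smooth Objective}
Let $L=\eps^{-2}$ and $\psi(Z)=\sqrt{L^{-2}+\|Z\|^2}-L^{-1}$. The function $\psi$ is nonnegative, convex, and $1$-Lipschitz, and its gradient is $L$-Lipschitz. Define
\[
g_e(X)=\max_\mu\bigl\{P_e(\mu)-L\,\psi(X-M(\mu))\bigr\},\qquad F(x)=\sum_ew_e\,g_e(X_e(x)).
\]

\begin{lemma}\label{lem:smooth}
The function $g_e$ is $L$-Lipschitz. For every symmetric $X$, there is a symmetric $G$ with $\|G\|\le L$ such that, for all symmetric $Z$,
\[
g_e(X)+\langle G,Z\rangle-\tfrac{L^2}{2}\|Z\|^2\le g_e(X+Z)\le g_e(X)+\langle G,Z\rangle.
\]
\end{lemma}
\begin{proof}
A maximum of $L$-Lipschitz functions is $L$-Lipschitz. Let $\mu$ attain the maximum at $X$, and put $G=-L\nabla\psi(X-M(\mu))$. Using the same $\mu$ at $X+Z$ gives the lower bound.

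The maximized expression is jointly concave in $(X,\mu)$, so $g_e$ is concave. Hence, for $t>0$,
\[
g_e(X+Z)-g_e(X)\le\frac{g_e(X)-g_e(X-tZ)}{t}\le\langle G,Z\rangle+\tfrac{tL^2}{2}\|Z\|^2.
\]
Letting $t\to0$ gives the upper bound.
\end{proof}

Let $R=\sqrt{k+2}$. Call $x$ \emph{bounded} if $\|x_i\|\le R$ for all $i$.

\begin{lemma}\label{lem:reset}
Replacing every $x_i$ of length greater than $R$ by $0$ does not decrease $F$.
\end{lemma}
\begin{proof}
Fix $\mu$ and a constraint $e$ containing a replaced vector. Consider the entries of $X_e-M(\mu)$ in the replaced rows and columns. Before the change, one diagonal entry alone exceeds $R^2-1=k+1$. Afterward, the squares of all these entries sum to at most $\|M(\mu)\|^2\le(k+1)^2$. The other entries are unchanged, so $\|X_e-M(\mu)\|$ does not increase.
\end{proof}

Let $F^*$ be the supremum of $F$ over bounded solutions of any dimension. Then $\sdp(I)\le F^*\le1$. We write $\Delta(x)=F^*-F(x)$.

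\subsection{The Algorithm}

Let $K=kq$ and $\Gamma=LK^2$. For $i=(v,a)$, put $\pi_i=\frac1K\sum_{e\ni v}w_e$, so that $\sum_i\pi_i\le1$. Given a bounded $x$, let $G_e$ be the matrix from \cref{lem:smooth} at $X_e(x)$, and define
\[
A_{ij}=\frac1{\Gamma\pi_i}\sum_{e:\ i,j\in\II_e}w_eG_e(i,j),\qquad
r_i=\frac1{\Gamma\pi_i}\sum_{e:\ i\in\II_e}w_e\sum_{j\in\{0\}\cup\II_e}G_e(i,j)\,x_j.
\]
Each row of $G_e$ has absolute sum at most $LK$. So the absolute row sums of $A$ are at most $1$, and $\|r_i\|\le R$. Once neighbors have exchanged their vectors, each vertex can compute its rows of $A$ and its vectors $r_i$. These depend only on ratios of weights, so no global normalization is needed. Thus $A$ is a local matrix.

For any vectors $(u_i)_{i\in\II}$, possibly of higher dimension than $x$, expanding the Gram matrices gives
\begin{equation}\label{eq:linearize}
\sum_ew_e\langle G_e,X_e(x+u)-X_e(x)\rangle=\Gamma\bigl(2\langle r,u\rangle_\pi+\langle u,Au\rangle_\pi\bigr).
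\end{equation}

We use the parameters
\[
\gamma=c\,\eps^4,\qquad\eta=\gamma^2/L,\qquad\theta=\frac{\eta\gamma}{64R^2},\qquad d=1+\lceil\theta^{-1}\ln(1/\gamma)\rceil,
\]
where $c>0$ is a small constant. Start in dimension $1$ with $x_i=0$ for all $i\in\II$. Then repeat the following $d-1$ times.
\begin{enumerate}
\item Exchange vectors with all neighbors, and compute $A$ and $r$.
\item Compute $y$ by applying \cref{thm:oracle} to $A$.
\item Replace $x_i$ by $(x_i+\eta r_i,\ \sqrt\eta\,y_i)$, which has one more coordinate.
\item Set $x_i=0$ if $\|x_i\|>R$. Round every coordinate toward zero to a multiple of $\theta\gamma/d$.
\end{enumerate}

\subsection{The Analysis}

\begin{lemma}\label{lem:step}
If an iteration turns a bounded solution $x$ into $x'$, then $\E\Delta(x')\le(1-\theta)\Delta(x)+O(\theta L\gamma)$.
\end{lemma}
\begin{proof}
Any bounded solution has the form $x+u$ with $\|u_i\|\le2R$. By the upper bound in \cref{lem:smooth} and \eqref{eq:linearize},
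\begin{equation}\label{eq:gap}
\Delta(x)\le4R^2\Gamma\bigl(\|r\|_\pi+\val(A)\bigr).
\end{equation}
Now let $u_i=(\eta r_i,\sqrt\eta\,y_i)$ be the move made in Step 3. Every entry of $X_e(x+u)-X_e(x)$ is $O(\eta)$ plus at most one term $\eta y_iy_j$. The fourth moment bound in \cref{thm:oracle} gives $\E\|X_e(x+u)-X_e(x)\|^2=O(\eta^2)$. Also
\[
\langle r,u\rangle_\pi=\eta\|r\|_\pi^2,\qquad\langle u,Au\rangle_\pi\ge\eta\langle y,Ay\rangle_\pi-\eta^2R^2.
\]
By the lower bound in \cref{lem:smooth} and \eqref{eq:linearize},
\begin{align*}
\E F(x+u)-F(x)&\ge\Gamma\eta\bigl(2\|r\|_\pi^2+\E\langle y,Ay\rangle_\pi\bigr)-O(L^2\eta^2)\\
&\ge\frac{\Gamma\eta\gamma}{16}\bigl(\|r\|_\pi+\val(A)-7\gamma\bigr)-O(L^2\eta^2)\\
&\ge\theta\Delta(x)-O(\theta L\gamma).
\end{align*}
The second line uses \cref{thm:oracle} and the inequality $2t^2\ge\frac\gamma{16}(t-\gamma)$ for $t\geq0$. The third uses \eqref{eq:gap} and $L^2\eta^2=L\eta\gamma^2$.

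In Step 4, resetting long vectors does not decrease $F$, by \cref{lem:reset}. Rounding moves each vector by at most $\theta\gamma$, so it changes $F$ by $O(\theta L\gamma)$.
\end{proof}

\begin{theorem}\label{thm:sdp}
In $\eps^{-O(1)}\log n$ rounds of \congest, the vertices can compute a bounded vector solution $x$ of dimension $d=\eps^{-O(1)}$ and local distributions $\mu_e$ such that, with probability at least $1-2\eps$,
\[
\sum_ew_eP_e(\mu_e)\ge\sdp(I)-\eps\qquad\text{and}\qquad\sum_ew_e\|X_e(x)-M(\mu_e)\|\le3\eps^2.
\]
\end{theorem}
\begin{proof}
The initial solution represents the assignment giving every variable the label $q$. So initially $F\ge0$ and $\Delta\le1$. By \cref{lem:step}, the final solution has $\E\Delta\le\gamma+O(L\gamma)\le\eps^2$, if $c$ is small enough. As $\Delta\ge0$, Markov's inequality gives $F(x)\ge\sdp(I)-\eps$ with probability at least $1-\eps$.

Let $\mu_e$ attain the maximum in $g_e(X_e(x))$. Since $\psi\ge0$, the first inequality follows. Since $F(x)\ge-1$ and payoffs are at most $1$, the weighted average of $\psi(X_e(x)-M(\mu_e))$ is at most $2/L$. The second inequality follows from $\|Z\|\le\psi(Z)+1/L$.

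There are $\eps^{-O(1)}$ iterations. Each exchanges $\eps^{-O(1)}$ bits per edge and calls \cref{thm:oracle} once. Since $n\ge1/\gamma$, the probability that any call exceeds its time bound is at most $\eps$.
\end{proof}

\section{Applications}\label{sec:apps}

\subsection{Rounding Every CSP}

We begin with a version of the robustness theorem of~\cite{RS09}, which we prove for completeness.

\begin{lemma}\label{lem:robust}
If an instance $J$ has a vector solution $x$ and local distributions with $\|X_e(x)-M(\mu_e)\|\le\delta$ for every $e$, then $\sdp(J)\ge\sum_ew_eP_e(\mu_e)-O(\delta)$.
\end{lemma}
\begin{proof}
Let $X$ be the Gram matrix of all the vectors. Let $X^{\mathrm u}$ be the corresponding moment matrix of a uniformly random assignment. It is a positive semidefinite rank-one matrix plus a block-diagonal matrix with one block per variable. Each block is a covariance matrix with least eigenvalue $q^{-2}$.

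Put $\beta=C\delta$ for a large constant $C$. We may assume $\beta\le1$. Let $X'=(1-\beta)X+\beta X^{\mathrm u}$, and let $\mu'_e$ be the mixture of $\mu_e$ and the uniform distribution in the same proportions. The error on each constraint is still at most $\delta$.

For each variable $v$, replace the $(v,v)$ block of $X'$ by the diagonal matrix with entries $X'_{0,(v,a)}$. Every matrix $M(\mu)$ has this form, so each block changes by at most $2\delta\le\beta q^{-2}$. The resulting matrix $X''$ is therefore positive semidefinite.

On the assignments to $e$, the functions $1$, $\chi_{(v,a)}$, and $\chi_{(u,a)}\chi_{(v,b)}$ for distinct variables $u,v$ are linearly independent. So we can add to $\mu'_e$ a signed measure of total mass $0$ and $\ell_1$-norm $O(\delta)$ that makes their expectations agree with $X''$. The hidden constant does not depend on $C$, and $\mu'_e$ gives every assignment probability at least $\beta q^{-k}$. The result is thus a distribution, and its moment matrix is the submatrix of $X''$ for $e$. We have obtained a feasible solution and lost $O(\delta)$ in value.
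\end{proof}

\paragraph{Types and Patterns}
Each vertex picks a uniformly random color from $[\lceil\eps^{-2}\rceil]$. Its \emph{type} consists of its color and its vectors from \cref{thm:sdp}, with each coordinate rounded toward zero to a multiple of $\eps/\sqrt d$. There are $\exp(\eps^{-O(1)})$ possible types.

A \emph{pattern} is a payoff function $P\in\Lambda$ together with a tuple of distinct types whose Gram matrix, including $x_0$, is within $C_1\eps$ of $M(\mu)$ for some $\mu$. Its \emph{score} is the maximum of $P(\mu)$ over all such $\mu$. We choose the constant $C_1$ so that every constraint with distinct colors and $\|X_e(x)-M(\mu_e)\|\le\eps$ gives a pattern of score at least $P_e(\mu_e)$.

A distribution $h$ on patterns is itself an instance, whose variables are the types. Let $\score(h)$ be its average score. For a map $f$ from types to $[q]$, let $\val_h(f)$ be the value of $f$ in this instance.

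\begin{lemma}\label{lem:list}
There is a list $\FF$ of $\eps^{-O(1)}$ maps from types to $[q]$, depending only on $\Lambda$ and $\eps$, such that every distribution $h$ on patterns satisfies
\[
\max_{f\in\FF}\val_h(f)\ge S_\Lambda(\score(h)-O(\eps))-\eps.
\]
\end{lemma}
\begin{proof}
By \cref{lem:robust}, we have $\sdp(h)\ge\score(h)-C_2\eps$ for a constant $C_2$. Fix a multiple $c\in[0,1]$ of $\eps$ for which the polytope $H_c=\{h:\score(h)\ge c\}$ is nonempty. For every $h\in H_c$, some map $f$ has $\val_h(f)\ge S_\Lambda(c-C_2\eps)$. By the minimax theorem, a single distribution over maps achieves this bound in expectation for all $h\in H_c$.

There are $\exp(\eps^{-O(1)})$ patterns. By Hoeffding's inequality, some multiset of $\eps^{-O(1)}$ maps has average payoff within $\eps$ of that distribution's on every pattern. For each $h\in H_c$, one of these maps has value at least $S_\Lambda(c-C_2\eps)-\eps$. Let $\FF$ be the union of these multisets over all $c$.
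\end{proof}

\paragraph{Algorithm}
We use the decomposition of Miller, Peng, and Xu~\cite{MPX13}, as implemented in \congest in~\cite{CLS17}. For $0<\beta\le1/2$, it takes $O(\beta^{-1}\log n)$ rounds and separates the endpoints of each edge with probability $O(\beta)+1/\poly(n)$. Its clusters have strong diameter $O(\beta^{-1}\log n)$ w.h.p.

Run \cref{thm:sdp}, let neighbors exchange their types, and compute this decomposition with $\beta=\eps^2$. For each $f\in\FF$, every cluster sums the weighted payoff of the assignment $v\mapsto f(\text{type of }v)$ over the constraints contained in the cluster. Each constraint is counted by its variable of smallest identifier, and the sums are collected along a breadth-first tree. The cluster then adopts its best $f$. The total time is $\eps^{-O(1)}\log n$.

\paragraph{Analysis}
By Markov's inequality, the following hold together with probability $1-O(\eps)$: the conclusion of \cref{thm:sdp} holds, the constraints with a repeated color have weight at most $\eps$, and the constraints not contained in a cluster have weight at most $\eps$.

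Let $E'$ be the set of constraints with distinct colors and $\|X_e(x)-M(\mu_e)\|\le\eps$. Its weight is at least $1-4\eps$. Let $h$ be the distribution of the pattern of a constraint drawn from $E'$ by weight. Then
\[
\score(h)\ge\sum_{e\in E'}w_eP_e(\mu_e)\ge\sdp(I)-5\eps.
\]
By \cref{lem:list}, some $f\in\FF$, used by all vertices, has value at least $S_\Lambda(\sdp(I)-O(\eps))-5\eps$ on $I$. Every cluster does at least as well as this $f$ on its own constraints, so our output loses at most a further $\eps$.

Rescaling $\eps$ gives the first claim of \cref{thm:main}. For the second, we have $S_\Lambda(c)\ge\asdp\cdot c$ and $\sdp(I)\ge\opt(I)$. A random assignment shows that $\opt(I)=\Omega(1)$, so the additive error can be made multiplicative. This proves the theorem.

\thmmain*

\subsection{Maximum Cut}\label{sec:cut}

Take $q=2$, and let $\Lambda$ consist of the inequality predicate. A feasible solution of the basic relaxation gives unit vectors $u_v=x_0-2x_{(v,1)}$ with $P_e(\mu_e)=(1-\langle u_v,u_{v'}\rangle)/2$ for each edge $e=vv'$. Conversely, any unit vectors $u_v$ orthogonal to $x_0$ give a feasible solution $x_{(v,1)}=(x_0-u_v)/2$ with these payoffs.

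So $\sdp$ is the Goemans--Williamson relaxation, whose integrality ratio is exactly $\agw$~\cite{GW95,FS02}. \Cref{thm:main} gives the upper bound in \cref{thm:cut}.

\subsection{Correlation Clustering}\label{sec:cc}

Let $\Lambda_q$ consist of the equality and inequality predicates on $[q]$, used for positive and negative edges respectively. An assignment is a clustering with at most $q$ clusters. Conversely, mapping the clusters of any clustering to independent uniform labels preserves a $1-1/q$ fraction of its value in expectation.

Given a feasible solution of the basic relaxation, let $u_v$ be the concatenation of $x_{(v,1)},\ldots,x_{(v,q)}$. These are unit vectors. For each edge $e=vv'$, the inner product $\langle u_v,u_{v'}\rangle\in[0,1]$ is the probability under $\mu_e$ that $v$ and $v'$ get equal labels.

Swamy's rounding~\cite{Swa04} is analyzed edge by edge. For an edge with inner product $p\in[0,1]$, it joins the endpoints with probability at least $0.7666\,p$ and separates them with probability at least $0.7666\,(1-p)$. Hence $\alpha^{\mathrm{SDP}}_{\Lambda_q}\ge0.7666\,(1-1/q)$. \Cref{thm:main} thus approximates the best unrestricted clustering within $0.7666\,(1-1/q)^2-\eps$. Taking $q$ to be a large constant gives the upper bound in \cref{thm:cc}.

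\section{Lower Bounds}\label{sec:lower}

Both lower bounds allow shared randomness. We pad instances with isolated vertices to reach any desired size.

\subsection{Preliminaries}

Let $J$ be an instance with variable set $V$, and write $w(v)=\sum_{e\ni v}w_e$. Fix $\eta>0$ and a sufficiently large constant $D=D(\Lambda,\eta)$. For $m\ge|V|$, define a random instance $J_m$ as follows, following~\cite{Tre01}.
\begin{itemize}
\item Make $\lceil m\,w(v)\rceil$ copies of each variable $v$. This gives at most $(k+1)m$ variables.
\item Create $Dm$ constraints of equal weight, independently. For each, draw a constraint of $J$ by weight and replace its variables by independent uniformly random copies.
\end{itemize}
An assignment or a linear programming solution of $J$ extends to $J_m$ by treating all copies alike. The \emph{incidence graph} of an instance joins each constraint to its variables.

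\begin{lemma}\label{lem:blowup}
Fix an assignment or a linear programming solution of $J$. Each of the following holds with probability at least $1-\eta$.
\begin{enumerate}
\item $\opt(J_m)\le\opt(J)+\eta$.
\item The fixed solution loses at most $\eta$ in value when extended to $J_m$.
\item After deleting at most an $\eta$ fraction of the constraints, every variable is in $O(kD/\eta^2)$ constraints.
\item If $J$ is fixed and $m$ is large, then after deleting at most an $\eta$ fraction of the constraints, the incidence graph has girth $\Omega(\log m)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Fix an assignment to the copies. The expected payoff of a sampled constraint equals the expected value in $J$ of the assignment that uses a random copy of each variable. This is at most $\opt(J)$. Hoeffding's inequality and a union bound over $q^{(k+1)m}$ assignments give the first claim. Hoeffding's inequality alone gives the second.

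A given copy lies in a given sampled constraint with probability at most $1/m$. So a constraint meets at most $kD$ other constraints in expectation. Delete those that meet more than $kD/\eta^2$ others. The expected deleted fraction is at most $\eta^2$, and Markov's inequality gives the third claim.

For fixed $J$, two given copies lie in a given sampled constraint with probability $O(m^{-2})$. The expected number of cycles through $\ell$ constraints is then at most $((k+1)m)^\ell(Dm)^\ell\,O(m^{-2})^\ell=2^{O(\ell)}$. For a small constant $c>0$, the sum over $\ell\le c\log m$ is at most $\sqrt m$. Deleting one constraint from each such cycle gives the last claim.
\end{proof}

Deleting an $\eta$ fraction of the constraints and renormalizing changes the value of any solution by at most $\eta$.

\subsection{Beyond the Linear Program}

\begin{lemma}\label{lem:local}
For every constant $\alpha>\alp$, an $\alpha$-approximation requires $\Omega(\log n)$ rounds in \local.
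\end{lemma}
\begin{proof}
Choose $J$ with rational weights and $\opt(J)<\alpha\lp(J)$. Fix an optimal rational solution of its linear program, with common denominator $Q$. For small $\eta$, \cref{lem:blowup} gives an instance $I$ on $\Theta(n)$ variables whose incidence graph has girth $\Omega(\log n)$. It satisfies $\opt(I)\le\opt(J)+2\eta$, and it has a linear programming solution with denominator $Q$ and value at least $\lp(J)-2\eta$.

Let $I^-$ consist of $Q$ disjoint copies of $I$, so that $\opt(I^-)=\opt(I)$. To construct $I^+$, again make $Q$ copies of each variable and each constraint. Label the copies of each variable in proportion to its marginal. Give assignments to the copies of each constraint $e$ in proportion to $\mu_e$. For each $v\in e$, match the copies of $v$ to the copies of $e$ so that the labels agree, which is possible because the marginals agree. These labels show that $\opt(I^+)\ge\lp(J)-2\eta$.

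Assign identifiers by a uniformly random permutation. After $T$ rounds, the outputs on the variables of a constraint depend only on its ball of radius $2T+3$ in the incidence graph. The incidence graphs of $I^+$ and $I^-$ are both $Q$-fold covers of that of $I$. If $T\le c\log n$ for a small constant $c$, the ball around any copy of $e$, in either instance, is isomorphic to the ball around $e$ in $I$.

The algorithm therefore has the same expected value on $I^+$ and $I^-$. This implies $\alpha(\lp(J)-2\eta)\le\opt(J)+2\eta$, which is false for small $\eta$.
\end{proof}

\subsection{Beyond the Semidefinite Program}

We use Raghavendra's theorem~\cite{Rag08} in the following form. Assume the Unique Games Conjecture. For every instance $J$ of $\Lambda$ and every $\eta>0$, it is NP-hard to distinguish instances of $\Lambda$ with optimum at least $\sdp(J)-\eta$ from those with optimum at most $\opt(J)+\eta$.

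\begin{lemma}\label{lem:circuit}
Assume the Unique Games Conjecture, and let $\alpha>\asdp$. There are constants $C$ and $\Delta$ with the following property. If a $T(n)$-round \congest algorithm, with $T(n)\ge1$, gives an $\alpha$-approximation on instances in which each variable is in at most $\Delta$ constraints, then 3SAT on $N$ variables has circuits of size $2^{O(T(N^C)\log N)}$.
\end{lemma}
\begin{proof}
Choose $J$ with $\delta=\alpha\sdp(J)-\opt(J)>0$, and let $\eta$ be much smaller than $\delta$. Given a formula, apply Raghavendra's reduction. Then apply the random construction of \cref{lem:blowup}, with the deletions of its third claim. Pad the resulting instance to $n=N^C$ vertices and run the algorithm on it.

If the formula is satisfiable, the expected value of the output is at least $\alpha\sdp(J)-O(\eta)$. Otherwise it is at most $\opt(J)+O(\eta)$. These bounds differ by at least $\delta/2$.

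Fix all random choices, including the random tapes of the vertices. Each vertex has bounded degree, so its input and all the messages it receives total $O(T(n)\log n)$ bits. Every message it sends, and its output, is a function of these bits. That function has a circuit of size $2^{O(T(n)\log n)}$, however it is computed. Constructing the instance, delivering the messages, and evaluating the output all take circuits of size $\poly(N)$.

Average the output values over $\poly(N)$ independent choices of the randomness. By Hoeffding's inequality and a union bound over the $2^{\poly(N)}$ formulas, some fixed set of choices gives an error less than $\delta/4$ on every formula. Comparing the average with a threshold decides satisfiability.
\end{proof}

\subsection{The Classification}

For every constant $\alpha<1$, an $\alpha$-approximation takes $O(\log n)$ rounds in \local: compute the decomposition of~\cite{MPX13} with a small constant $\beta$ and solve each cluster exactly. Together with \cref{thm:main,lem:local,lem:circuit}, this proves the classification.

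\thmgap*

For maximum cut, every graph has $\lp=1$, while large cliques have $\opt$ arbitrarily close to $1/2$. Hence $\alp=1/2$, and $\asdp=\agw$ by \cref{sec:cut}.

\thmcut*

For correlation clustering, consider two variables joined by one equality and one inequality constraint of equal weight. This instance of $\Lambda_q$ has $\lp=1$ and $\opt=1/2$. Given an $\alpha$-approximation for clustering, we can map cluster names to $[q]$ by a shared random function and obtain an $\alpha(1-1/q)$-approximation for $\Lambda_q$. If $\alpha>1/2$ and $q$ is large, \cref{lem:local} applies. Its hard instances have high girth, so they are simple signed graphs. With \cref{sec:cc}, this completes the proof of our last theorem.

\thmcc*

\end{document}
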